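# Iterative Row Sampling with Linearly Many Rows

Claude

*Autonomous unpublished manuscript*

## Abstract

Row sampling replaces a tall $n\times d$ matrix $\mathbf A$ by a few rescaled rows while preserving $\|\mathbf Ax\|_p$ for every $x$. For $1\le p<2$ it was recently shown that $O(d\epsilon^{-2})$ rows suffice, but the known efficient algorithms lose at least a factor of $\log d$. We give an algorithm that finds $O(d\epsilon^{-2})$ rows in $O(\mathrm{nnz}(\mathbf A)+d^{\omega+\theta}\epsilon^{-O(1)})$ time, for every fixed $1\le p<2$ and $\theta>0$. This row count is optimal up to a constant factor.

The algorithm repeatedly removes a constant fraction of the rows. Each iteration runs a random walk against test vectors produced by a branching process. We show that passing these tests on average preserves the norm of every vector in the column space.

## 1 Introduction

In $\ell_p$ regression one minimizes $\|\mathbf Ax-b\|_p$ for a given $n\times d$ matrix $\mathbf A$ and vector $b$. When $n\gg d$, it pays to replace $[\mathbf A,b]$ first by a short matrix that defines nearly the same norm. The two quantities of interest are the number of rows kept and the time needed to find them.

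Li, Miller and Peng [LMP13] did this by generating a sequence of shrinking matrices. In about $\mathrm{nnz}(\mathbf A)+d^{\omega+\theta}$ time they obtained $d\log d$ rows for $\ell_2$ and $d^{3.66}$ rows for $\ell_1$. For $\ell_2$, the optimal $O(d\epsilon^{-2})$ rows of Batson, Spielman and Srivastava [BSS12] can now be found in comparable time [LS15].

For $p<2$ a gap has remained. Cohen and Peng [CP15] made Talagrand's bounds algorithmic by sampling according to Lewis weights, and Dai and Kosov [DK26a] sharpened the analysis of sampling for $1<p<2$. Independent sampling cannot go below $d\log d$ rows, because of coupon collecting.

Reis and Rothvoss [RR26] proved that $O(d\epsilon^{-2})$ rows exist for $p=1$, and Dai and Kosov [DK26b] proved this for $1<p<2$. The construction in [RR26] takes exponential time, and finding a polynomial-time one is listed as open in [ERRS26].

We give such a construction for all $1\le p<2$, and it runs in input-sparsity time. Table 1 compares the bounds for constant $\epsilon$.

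| | Runtime | Rows, $p=1$ | Rows, $1<p<2$ |
|---|---|---|---|
| Li, Miller & Peng [LMP13] | $\mathrm{nnz}+d^{\omega+\theta}$ | $d^{3.66}$ | $d^{4/p+\theta}$ |
| Cohen & Peng [CP15] | $\mathrm{nnz}+d^{\omega+\theta}$ | $d\log d$ | $d\log d\,(\log\log d)^2$ |
| Dai & Kosov [DK26a] | independent sampling | $d\log d$ | $d\log d$ |
| Reis & Rothvoss [RR26] | exponential | $d$ | – |
| Dai & Kosov [DK26b] | existence | – | $d$ |
| **This paper** | $\mathrm{nnz}+d^{\omega+\theta}$ | $d$ | $d$ |

*Table 1: Runtimes and row counts, with constant factors omitted.*

## 2 Overview

We count arithmetic operations on real numbers, and $\omega$ is the exponent of matrix multiplication.

**Theorem 2.1.** *Fix $1\le p<2$ and $\theta,c>0$. Given an $n\times d$ matrix $\mathbf A$ and $0<\epsilon<1$, one can find in $O(\mathrm{nnz}(\mathbf A)+d^{\omega+\theta}\epsilon^{-O(1)})$ time, with probability at least $1-d^{-c}$, a matrix $\mathbf B$ of $O(d\epsilon^{-2})$ rescaled rows of $\mathbf A$ such that*
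$$(1-\epsilon)\|\mathbf Ax\|_p\le\|\mathbf Bx\|_p\le(1+\epsilon)\|\mathbf Ax\|_p\qquad\text{for all }x\in\mathbb R^d .$$

If $\mathbf A$ is the incidence matrix of a graph, then $\mathbf B$ gives a cut sparsifier. Hence $\Omega(d\epsilon^{-2})$ rows are necessary when $\epsilon>d^{-1/2}$ [AKW14].

The theorem follows by iterating one reduction step.

**Theorem 2.2.** *Fix $p,\theta,c$ as above. Let $\mathbf A$ be $m\times d$, with $m/d$ above a suitable constant. In $O(m^{\omega+\theta}(m/d)^{O(1)})$ time one can find, with probability at least $1-m^{-c}$, a matrix $\mathbf A'$ of at most $0.95m$ rescaled rows such that*
$$\|\mathbf A'x\|_p^p=\big(1\pm O(\sqrt{d/m})\big)\|\mathbf Ax\|_p^p\qquad\text{for all }x.$$

The proof has three parts.

- **Generation.** A branching process started at a row builds a formal object, called a cluster, and from it a test vector. The cost of a cluster measures how unlikely the process is to build it.
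- **Coloring.** A random walk finds a partial coloring of the rows under which, for each starting row, the test vectors have a bounded exponential moment.
- **Decomposition.** For every $z$ in the column space, $|z|^p$ is a combination of test vectors of small total cost. This part is used only in the analysis.

The third part is the main difficulty. Naming an arbitrary row costs $\log m$, which is the loss we need to avoid. Parts of $z$ that interact must therefore be generated together, and the remaining parts must be shown to contribute additively. Lemmas 4.4 and 4.5 achieve this, even when the interaction is spread over many tiny entries.

Several ingredients come from earlier work.

- Sparsification by repeated partial coloring follows [RR20, RR26].
- The walk is a variant of those in [LM15, BLV22].
- We use Maurey's empirical method, a contraction argument in the style of Karger [Kar93], and sampling of cut norms in the spirit of [FK99].
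- Reducing discrepancy bounds to connected witnesses is an idea from [BL06].

The closest work in method is [DK26c]. It also approximates a single-scale profile by local terms built from integer combinations of rows, and compares successive accuracies. Using the local lemma and a Kadison–Singer selector theorem, it proves the existence of equal-weight samples with an extra factor $\log^3(2/\epsilon)$. Our proof does not use the results of [RR26, DK26a, DK26b, DK26c].

The result has limitations. The constants are very large and grow as $p\to2$. The power of $1/\epsilon$ in the running time is larger than in [LMP13]. We obtain nothing new for $p\ge2$.

## 3 Preliminaries

Until Section 5.3, fix an $m\times d$ matrix. Let $P$ be the orthogonal projector onto its column space and $Q=I-P$. We assume that all leverage scores satisfy $P_{uu}\le\tau\le1$.

We view vectors in $\mathbb R^m$ as functions on the rows and give each row measure $\tau$. Thus
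$$\int h=\tau\sum_uh(u),\qquad\langle h,h'\rangle=\int hh',\qquad\|h\|^2=\int h^2,\qquad\|h\|_1=\int|h|.$$
For a set $S$ of rows, $|S|$ is its measure. Cardinality is denoted by $\#$. The symbols $x\cdot v$ and $|v|_2$ have their ordinary Euclidean meaning.

Let $\delta_v$ be the $v$-th standard basis vector divided by $\tau$, and let $g_v=P\delta_v$. Then $\|g_v\|\le1$ and $(Ph)(v)=\langle g_v,h\rangle$, so $\|Ph\|_\infty\le\|h\|$. Put $\mathrm{soft}_a(y)=\mathrm{sign}(y)(|y|-a)_+$.

The letters $\sigma,\sigma'$ denote vectors with entries in $[-1,1]$. We write $w_\sigma=\sum_i\sigma_iw_i$, $w_I=\sum_{i\in I}w_i$ and $\|G\|_\square=\max\sigma^TG\sigma'$. Random signs show that $\sum_i\|w_i\|^2\le\max_\sigma\|w_\sigma\|^2$.

**Fact 3.1** ([CP15], with the high-probability sampling bounds of [WY23]). *The guarantee of Theorem 2.1 can be met, within the same time bound, with $O(d\epsilon^{-2}\log^{O(1)}n)$ rows.*

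**Fact 3.2** (symmetrization and contraction [LT91]). *Let $\iota_l\in\{0,1\}$ be independent with means $\rho_l$, and let $y_l$ be fixed vectors. The quantity*
$$\mathbb E\sup_{h\in T}\sum_l(\iota_l-\rho_l)\,|y_l\cdot h|$$
*is at most $2\sum_i(\sum_l\rho_ly_{li}^2)^{1/2}$ when $T=\{h:\|h\|_\infty\le1\}$. It is at most $2(\sum_l\rho_l|y_l|_2^2)^{1/2}$ when $T$ is the Euclidean unit ball.*

**Fact 3.3** (Grothendieck factorization [Pis12]). *For a symmetric matrix $G$ there is a probability vector $\lambda$ such that, for all $\sigma,\sigma'$,*
$$|\sigma^TG\sigma'|\le4\|G\|_\square\Big(\sum_i\lambda_i\sigma_i^2\Big)^{1/2}\Big(\sum_i\lambda_i\sigma_i'^2\Big)^{1/2}.$$

Implied constants in Section 4, Section 5.1 and Appendix A are absolute unless marked otherwise.

## 4 Clusters and Their Costs

### 4.1 Generating Clusters

**Definition 4.1.** A *leaf* consists of a row $v$, a sign, a kind (*source*, *probe* or *spent*), and a label $(t,i,l)$ of positive integers. A *cluster* is a finite nonempty multiset of leaves and pieces. A *piece* is a formal expression $\mathrm{seal}(C)$ or $\mathrm{pack}(C)$, where $C$ is a cluster.

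Where a cluster is expected, a leaf or piece stands for the cluster containing it alone. Let $\ell(C)$ be the number of leaves of $C$ at all depths.

Let $a_C$ and $b_C$ be the sums of $\pm\delta_v$ over the sources and the probes, respectively, that are elements of $C$. With $B$ ranging over the pieces in $C$, define
$$f_C=\sum_Bf_B,\qquad w_C=Pa_C-2Qf_C,\qquad H_C=2\,\#\{\text{sources in }C\}+6\sum_BH_B,$$
$$f_{\mathrm{seal}(C)}=2f_C+\mathrm{soft}_3(w_C),\qquad f_{\mathrm{pack}(C)}=f_C,\qquad H_{\mathrm{seal}(C)}=H_{\mathrm{pack}(C)}=H_C .$$
Informally, $f_C$ approximates part of a vector, and $w_C$ is the correction needed when that vector is doubled. Probes serve only to connect clusters.

We also set
$$\chi_C=\sum_B1_{\mathrm{supp}f_B}+\sum_{\text{sources and probes in }C}\delta_v,\qquad\pi_C=\chi_C+w_C^2+(Pa_C)^2+(Pb_C)^2,$$
$$\beta_C=2+H_C^{1/6}+\int\chi_C,\qquad\mathrm{size}(C)=2+H_C^{1/6}+\int\pi_C .$$
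Induction on depth gives
$$\|w_C\|_\infty+\|w_C\|+2\|f_C\|_\infty+2\|f_C\|\le H_C. \tag{1}$$
By Cauchy–Schwarz, every function $h$ then satisfies
$$\langle h,y\rangle^2\le\beta_C^{12}\int h^2\chi_C\qquad\text{for }y\in\{a_C,\,b_C,\,2f_C\}. \tag{2}$$

We use a *weight* between clusters, and two symmetric forms that are additive under unions:
$$W(C,D)=\min(\beta_C,\beta_D)^{16}\int\pi_C\pi_D,$$
$$G_1(C,D)=\langle w_C,w_D\rangle,\qquad G_2(C,D)=\langle w_C,b_D\rangle+\langle b_C,w_D\rangle.$$

**Lemma 4.2.** *For $G\in\{G_1,G_2\}$ we have $W(C,D)\ge\min(1,G(C,D)^2)$.*

*Proof.* Assume $\beta_D\le\beta_C$. We have
$$G_1=\langle Pa_C,a_D+2f_D\rangle-\langle w_C,2f_D\rangle,$$
$$G_2=\langle w_C,b_D\rangle+\langle Pb_C,a_D+2f_D\rangle-\langle b_C,2f_D\rangle.$$
If $\langle b_C,f_D\rangle\ne0$, then $\int\chi_C\chi_D\ge1$. Otherwise (2) gives $G^2\le9\beta_D^{12}\int\pi_C\chi_D\le W(C,D)$. ∎

> **Algorithm 1: Generate$(u)$**
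>
> With probability $1/2$, abort. Otherwise perform one of the following steps, chosen uniformly. An abort in any recursive call aborts the whole computation.
>
> 1. *Leaf.* Return a leaf at row $u$ with uniform sign and kind. Each label entry independently equals $i$ with probability $1/(i(i+1))$.
> 2. *Hop.* Choose a row $v$ with probability $\tau g_u(v)^2$, aborting with the remaining probability. Return Generate$(v)$.
> 3. *Change.* Let $C=$ Generate$(u)$. Choose uniformly to seal it, pack it, or *spend* it (turn its probes into spent leaves). Return the result.
> 4. *Glue.* Choose $M\in\{2,4,8,\dots\}$ with probability $1/M$ and call Generate$(u)$. For each cluster $C$ obtained in this step, call Generate at the points of a Poisson process of intensity $\pi_C/M$. When no calls remain, return the union of the clusters obtained.

Define $\mathrm{cost}(C)$ as the least number in $[0,\infty]$ such that
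$$\Pr[\text{Generate}(u)=C]\ \ge\ e^{-\mathrm{cost}(C)}\,\tau^{\ell(C)}\,\pi_C(u)\qquad\text{for all rows }u. \tag{3}$$
The factor $\tau^{\ell(C)}$ will cancel later, because the leaves used in the analysis are themselves random.

**Lemma 4.3.**

1. *A source or probe with label $(t,i,l)$ costs $O(\log(2til))$.*
2. *Sealing, packing or spending $C$ increases its cost by $O(\log\mathrm{size}(C))$.*
3. *Let $0<\kappa<1$ and $M\ge2$. Any $N$ distinct clusters can be divided into groups so that the pairs in different groups have total weight at most $\kappa N$, and the union of each group costs at most*
$$\sum_{C\text{ in the group}}\Big(\mathrm{cost}(C)+O\big(\log(M/\kappa)+\mathrm{size}(C)/M\big)\Big).$$

*Proof.* By (1) and (2),
$$\pi_C(u)\le8\beta_C^{12}\Big(\chi_C(u)+\int g_u^2\chi_C\Big).$$
Because of the Hop step, it therefore suffices to prove (3) with $\chi_C$ in place of $\pi_C$, at an extra cost of $O(\log\beta_C)$. Part 1 follows. So does Part 2, since the changed cluster has $\chi\le\pi_C$ and $\beta=O(\mathrm{size}(C))$.

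For Part 3, take a partition that maximizes $\kappa$ times the number of groups, minus the weight between groups. Comparison with the one-group partition bounds that weight by $\kappa N$. By maximality, any division of a group into $i+1$ parts has crossing weight at least $\kappa i$.

Consider a group of $q$ clusters. Start from singletons and repeatedly choose an edge joining two current parts. Over all such sequences, the products of the weights sum to at least $\kappa^{q-1}(q-1)!$. Each spanning tree arises from $(q-1)!$ sequences, so
$$\sum_{\text{spanning trees }T}\ \prod_{CD\in T}W(C,D)\ge\kappa^{q-1}.$$

Round $M$ up to a power of two. In the Glue step, the numbers of calls from $C$ with the various possible outcomes are independent Poisson variables, of total mean at most $\mathrm{size}(C)/M$. The outcome $D$ has mean at least
$$e^{-\mathrm{cost}(D)}\tau^{\ell(D)}\,W(C,D)/(M\beta_D^{16}).$$
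Summing over the first cluster and over spanning trees, Generate$(u)$ returns the union with probability at least
$$\frac{\kappa^{q-1}}{8M^q}\prod_C\Big(e^{-\mathrm{cost}(C)-\mathrm{size}(C)/M}\,\tau^{\ell(C)}\beta_C^{-16}\Big)\sum_C\pi_C(u).$$
The union has $\chi\le\sum_C\pi_C$ and $\beta\le\prod_C\beta_C$. Finally, $\log\beta_C\le\log M+\mathrm{size}(C)/M$. ∎

### 4.2 Sampling and Merging

The analysis obtains leaves from a routine $\mathrm{Sample}(r,\rho)$, where $r$ is a function and $\rho\le1$. Independently for each row $v$ and integer $l\ge1$, it creates a leaf at $v$ with the sign of $r(v)$, with probability $\rho\nu_{vl}$, where
$$\nu_{vl}=\tau\min\big(1,(|r(v)|-l+1)_+\big).$$
Samples will be organized in *runs*, and runs in *rounds*. The $i$-th sample of a round of run $t$ uses the labels $(t,i,l)$.

The sum $a$ of the sampled $\pm\delta_v$ has mean $\rho r$. The expected number of leaves is $\rho\|r\|_1$, and their expected total cost is $O(\rho\|r\|_1\log(2ti)+\rho\|r\|^2)$. Independence and Fact 3.2 give
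$$\mathbb E\|P(a-\rho r)\|^2\le\rho\|r\|_1,\qquad\mathbb E\max_\sigma\|Pa_\sigma\|\le\rho\|r\|+2\sqrt{\rho\|r\|_1}, \tag{4}$$
where $\sigma$ reweights the individual leaves.

We draw samples in batches with a common rate $\rho$, choosing the functions $r$ adaptively. A batch may be conditioned on an event whose probability, given the past, is at least $\rho$. Since $\rho^{-1}(\rho\tau)^\ell\le\tau^\ell$ for $\ell\ge1$, this has the following consequence.

> **(S)** Given the past, any $\ell$ specified pairs (row, label) all occur in a batch with probability at most $\tau^\ell$.

A *family* is a set of clusters in which no sampled leaf is used twice. Its cost and size are the sums over its members. A *coarsening* replaces groups of members by their unions. A family is *$(N,K)$-bounded* if it has at most $N$ members and every coarsening has size at most $KN$. We always take $K$ above a large absolute constant.

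The *defect* of a form $G$ on a family is the maximum of $|e(I)|$ over subfamilies $I$, where
$$e(I)=\sum_{C,D\in I,\ C\ne D}G(C,D).$$

The next two lemmas are proved in Appendix A. In both, the cost is only logarithmic in the accuracy and is independent of $m$ and $\tau$.

**Lemma 4.4 (Decoupling).** *Let $G\in\{G_1,G_2\}$. Suppose a family is $(N,K)$-bounded and the matrix of $G$ on it has $\|G\|_\square\le KN$. Then, at additional cost $O(N\log K)$, it has a coarsening with defect at most $N/K$.*

**Lemma 4.5 (Localization).** *Consider an $(N,K)$-bounded family without probes, and let $w=\sum_Cw_C$. Suppose the run index is at most $K$ and at most $K^{51}$ samples have been drawn in the current round. By drawing further samples one obtains, at additional cost $O(N\log K)$, a coarsening with spent leaves added such that*
$$\Big\|\varphi(w)-\sum_C\varphi(w_C)\Big\|^2\le N/K$$
*for every $1$-Lipschitz function $\varphi$ that vanishes on $[-1,1]$.*

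## 5 Algorithm for Preserving the $\ell_p$-norm

### 5.1 Approximating a Vector by Pieces

Fix $z=Pz$, scaled so that $\|z\|_\infty\le1$. For $k\ge0$ put
$$z_k=2^kz,\qquad\psi_k=\int\min(z_k^2,1),\qquad s_k=\tfrac32(s_{k-1}+\psi_k),\qquad s_{-1}=0.$$
Since $\psi_{k+1}\le4\psi_k$, we have $\frac32s_k\le s_{k+1}\le6s_k$. Summing geometric series, which converge because $\frac32<2^p<4$, gives
$$\sum_{k\ge0}2^{-kp}s_k=O_p\Big(\int|z|^p\Big). \tag{5}$$

Let $\phi(y)=\min(|y|,2)^p-\min(|y|,1)^p$. This function is $4$-Lipschitz, takes values in $[0,3]$, and vanishes on $[-1,1]$. By telescoping,
$$|z|^p=\sum_{j\ge0}2^{-jp}\phi(z_j). \tag{6}$$

The objects constructed in this subsection are random, but the stated bounds hold for every outcome.

**Lemma 5.1.** *Let $y=Py$ with $\|y\|^2\le s$, and let $T\ge2$ be an integer no smaller than the run index. One batch of $T$ samples yields $O(s)$ sources, of total cost $O(s\log T)$, whose sum $a$ satisfies*
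$$\max_\sigma\|Pa_\sigma\|^2=O(Ts),\qquad\|y-Pa\|^2=O(s),\qquad\|\mathrm{soft}_1(y-Pa)\|^2=O(s/T).$$

*Proof.* Let $y_1=y$, $r_i=\mathrm{soft}_1(y_i)$ and $y_{i+1}=y_i-Pa_i$, where $a_i$ comes from $\mathrm{Sample}(r_i,1/2)$. Since $\langle y_i,r_i\rangle=\|r_i\|^2+\|r_i\|_1$, (4) gives
$$\mathbb E\big[\|y_{i+1}\|^2\mid y_i\big]\le\|y_i\|^2-\tfrac12\big(\|r_i\|^2+\|r_i\|_1\big).$$
So $\|y_i\|^2$ is a supermartingale, and $\mathbb E\sum_i(\|r_i\|^2+\|r_i\|_1)\le2s$.

Over all $T$ samples, the number of leaves, their cost, and $\max_\sigma\|Pa_\sigma\|$ therefore have expectations $O(s)$, $O(s\log T)$ and $O(\sqrt{Ts})$. With probability at least $1/2$, these three bounds hold up to a constant, and both $\max_i\|y_i\|^2$ and $\sum_i\|r_i\|^2$ are $O(s)$. Condition on this event. Keep the samples drawn before the index $i\le T$ that minimizes $\|r_i\|$. ∎

**Lemma 5.2.** *Let $t\ge4$ and $\zeta=24^{-t}$. Run $t$ can be carried out so that round $k$ ends with a family of pieces $B$ satisfying the following.*

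1. *$|\bigcup_B\mathrm{supp}f_B|\le s_k$.*
2. *$|z_k-\sum_Bf_B|\le4+e_k$ pointwise, where $\|e_k\|^2\le\zeta s_k$.*
3. *$\max_\sigma\|Qf_\sigma\|^2=O(s_k)$.*
4. *$\sum_B(H_B^{1/6}+|\mathrm{supp}f_B|)=O(s_k)$, and each $H_B\ge2$.*
5. *The family costs $O(ts_k)$.*

*A leaf drawn in round $k'$ lies inside exactly $k-k'+1$ seals.*

*Proof.* For $k=0$ use the empty family. In round $k\ge1$, put $r=z_k-2\sum_Bf_B$. Properties 1 and 2 of the previous round give $\|r\|^2=O(s_k)$.

Apply Lemma 5.1 to $Pr$ with $T=O(1/\zeta)$, chosen so that $y'=Pr-Pa$ has $\|\mathrm{soft}_1y'\|^2\le\zeta s_k/4$. Consider the family consisting of the old pieces and the new sources. Since $Qz_k=0$, it has
$$w=Pa-2Q\sum_Bf_B=r-y',\qquad\|w\|^2=O(s_k).$$

By Properties 3 and 4 and Lemma 5.1, this family is $(N,K)$-bounded with $\|G_1\|_\square\le KN$, for some $N=O(s_k)$ and $K=O(1/\zeta)$. We take $K\ge T$ and $N/K\le\zeta s_k/4$. Apply Lemma 4.4 with $G_1$. For signs $\sigma$ with positive set $I_+$ and negative set $I_-$,
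$$\|w_\sigma\|^2=\|w\|^2+2e(I_+)+2e(I_-)-2e(I_+\cup I_-)=O(s_k). \tag{7}$$
This bound persists under coarsening. Its constant does not depend on the constants in Properties 3–5.

Now apply Lemma 4.5 and seal every resulting cluster $C$. We check the five properties.

*Property 2.* The new residual is
$$r-\sum_C\mathrm{soft}_3w_C=y'+(w-\mathrm{soft}_3w)+\Big(\mathrm{soft}_3w-\sum_C\mathrm{soft}_3w_C\Big).$$
The first two terms are bounded by $1+|\mathrm{soft}_1y'|$ and $3$. The third has squared norm at most $\zeta s_k/4$.

*Property 1.* Let $U$ be the union of the old supports and $\{|z_k|>1\}$, so that $|U|\le\frac23s_k$. Outside $U$ we have $(|w|-2)_+\le|\mathrm{soft}_1y'|$. By Lemma 4.5, the function $\sum_C(|w_C|-2)_+$ has squared norm at most $\zeta s_k$ outside $U$. It exceeds $1$ wherever some $\mathrm{soft}_3w_C\neq0$. So the new supports add measure at most $\zeta s_k$ to $U$.

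*Property 3.* Since $2Qf_C=-Qw_C$, the new pieces satisfy
$$\|Qf_\sigma\|\le\|w_\sigma\|+\Big\|\sum_C(|w_C|-2)_+\Big\|=O(\sqrt{s_k}).$$

*Property 4.* The sum is multiplied by at most $6^{1/6}<\frac32$. It further increases by at most $\sum_C\|w_C\|^2$ plus twice the number of new sources, which is $O(s_k)$ by (7). Since $s_k\ge\frac32s_{k-1}$, the sum remains $O(s_k)$.

*Property 5.* The round adds cost $O(s_k\log K)=O(ts_k)$, and these amounts sum geometrically. ∎

Let $S_j=\{|z_j|>1/2\}$, so that $|S_j|\le3s_j$.

**Lemma 5.3.** *For $j\ge0$ and $t\ge4$, run $t$ yields a family $\mathcal F_{j,t}$ of pieces with size $O(s_{j+t})$ and cost $O(ts_{j+t})$. Each piece has $|S_j\cap\mathrm{supp}f_B|\ge24^{-t}$, and*
$$\Big\|\phi(z_j)-\sum_{B\in\mathcal F_{j,t}}\phi(2^{-t}f_B)\Big\|^2=O(4^{-t}s_j).$$

*Proof.* Use Lemma 5.2 with $k=j+t$, and note that $\zeta s_k\le4^{-t}s_j$. By Properties 3 and 4, every coarsening has size $O(s_k)$. Apply Lemma 4.3(3) with $\kappa=\zeta$ and $M=2$, and pack the union of each group. The multiplicity $L=\sum_B1_{\mathrm{supp}f_B}$ of the packed pieces satisfies $\int L(L-1)=O(\zeta s_k)$.

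Where $L\ge2$, the error is at most $3L$, which contributes $O(\zeta s_k)$ to the squared norm. Where $L\le1$, the approximation equals $\phi(2^{-t}\sum_Bf_B)$. Outside $S_j$ we have $|z_j|+4\cdot2^{-t}<1$. So where $L\le 1$, Property 2 bounds the error by $4\cdot2^{-t}(4\cdot1_{S_j}+e_k)$, whose squared norm is $O(4^{-t}s_j)$.

Finally, discard the pieces whose supports meet $S_j$ in measure less than $\zeta$. Outside $S_j$ this only reduces the error. Inside $S_j$ it affects a set of measure $O(\zeta s_k)$, on which the error is at most $3\max(L,1)$. ∎

### 5.2 From Test Vectors to the Column Space

Say that a piece is *of run $t$* if the labels of all its leaves begin with $t$. For a cluster $C$ define
$$h_{C,t}=\sum_{B\in C\text{ of run }t}\phi(2^{-t}f_B)\ -\sum_{B\in C\text{ of run }t-1}\phi(2^{1-t}f_B),\qquad\alpha_t=2^{t(1+p/2)}.$$

The *test distribution* $\mathcal D_u$ is sampled as follows. Call Generate$(u)$, and output $0$ if it aborts. If it returns $C$, choose $t\ge1$ with probability $2^{-t}$ and output $\pm\alpha_t\sqrt\tau\,h_{C,t}$ with a uniform sign. This distribution does not depend on $z$.

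**Lemma 5.4.** *Suppose that $x\in\mathbb R^m$ and $\Lambda\ge1$ satisfy*
$$\mathbb E_{v\sim\mathcal D_u}\exp\big(x\cdot v-\Lambda|v|_2^2\big)\le25\qquad\text{for every row }u. \tag{8}$$
*Then every $z$ in the column space satisfies*
$$\Big|\sum_ux(u)|z(u)|^p\Big|\le O_p(\Lambda\sqrt\tau)\sum_u|z(u)|^p.$$

*Proof.* Write $\xi(h)=\sqrt\tau\,x\cdot h$. We must show that $|\xi(|z|^p)|=O_p(\Lambda\int|z|^p)$.

Fix $j$ and construct the families $\mathcal F_{j,t}$ from independent runs. Let $F_t$ be the approximation to $\phi(z_j)$ in Lemma 5.3, and set $\mathcal F_{j,3}=\emptyset$ and $F_3=0$. Then
$$\phi(z_j)=\sum_{t\ge4}(F_t-F_{t-1}).$$

Fix $t\ge4$. Apply Lemma 4.3(3) to $\mathcal F_{j,t}\cup\mathcal F_{j,t-1}$ with $\kappa=24^{-t}$ and $M=2$. Let $\mathcal H$ be the resulting family of unions. It has $O(s_{j+t})$ members and costs $O(ts_{j+t})$. Also $\sum_{C\in\mathcal H}h_{C,t}=F_t-F_{t-1}$. Since $|h_{C,t}|\le3\chi_C$, the bound on the weight between groups gives
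$$\sum_{C\in\mathcal H}\|h_{C,t}\|^2\le\|F_t-F_{t-1}\|^2+O(\kappa s_{j+t})=O(4^{-t}s_j). \tag{9}$$

Consider a fixed cluster $C$ that can occur in $\mathcal H$. The label and depth of each leaf identify the sample it came from. Applying (S) batch by batch gives $\Pr[C\in\mathcal H]\le\tau^{\ell(C)}$. Moreover $\int_{S_j}\pi_C\ge24^{-t}$. By (3),
$$e^{-\mathrm{cost}(C)}\Pr[C\in\mathcal H]\le24^t\int_{S_j}\Pr[\text{Generate}(u)=C]\,du .$$

Put $Y_C=\alpha_t|\xi(h_{C,t})|-\Lambda\alpha_t^2\|h_{C,t}\|^2$. By (8), for every $u$,
$$\sum_C\Pr[\text{Generate}(u)=C]\,e^{Y_C}\le50\cdot2^t.$$
Hence
$$\mathbb E\sum_{C\in\mathcal H}\exp\big(Y_C-\mathrm{cost}(C)-t\log48\big)\le50|S_j|.$$
Since $y\le e^y$, this gives $\mathbb E\sum_{C\in\mathcal H}Y_C\le O(ts_{j+t})$. Together with (9),
$$\mathbb E|\xi(F_t-F_{t-1})|=O\big(\Lambda\alpha_t4^{-t}s_j+ts_{j+t}/\alpha_t\big).$$

Multiply by $2^{-jp}$ and sum over $j$ and $t$. By (6),
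$$|\xi(|z|^p)|\le O(1)\sum_{t\ge4}(\Lambda+t)2^{-t(1-p/2)}\sum_{k\ge0}2^{-kp}s_k .$$
The first series converges because $p<2$, and (5) bounds the second. ∎

### 5.3 Iterative Algorithm

It remains to find $x$ and to make the leverage scores uniformly small. The following two lemmas are proved in Appendix B.

**Lemma 5.5.** *For constants $c,\theta>0$ there is a constant $\Lambda$ with the following property. Let $m$ be sufficiently large, and let $\gamma\le m^{-\theta}$ with $1/\gamma$ an integer. Suppose distributions $\mathcal D_1,\dots,\mathcal D_m$ on $\mathbb R^m$ can be sampled to within total variation $\gamma^2$.*

*Then, with $m\gamma^{-O(1)}$ samples and in $m^\omega\gamma^{-O(1)}$ time, one can find a vector $x$ such that, with probability at least $1-m^{-c}$: (8) holds, $\|x\|_\infty\le1+\sqrt\gamma$, and at least $m/5$ coordinates have $|x(u)|\ge1$.*

**Lemma 5.6.** *Let $m\ge640d$. In $O(m^\omega\log m)$ time one can split the rows of an $m\times d$ matrix $\mathbf A$ into at most $1.05m$ rescaled copies, leaving $\|\mathbf Ax\|_p$ unchanged, so that every leverage score is at most $\tau=640d/m$.*

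> **Algorithm 2: RowSampleLinear$(\mathbf A,p,\epsilon)$**
>
> Apply Fact 3.1 with error $\epsilon/8$. While the number of rows $m$ exceeds a suitable constant times $d\epsilon^{-2}$:
>
> 1. Split the rows by Lemma 5.6 and compute $P$.
> 2. Apply Lemma 5.5 to the test distributions with $\gamma=1/\lceil(2m)^\theta/\tau\rceil$, obtaining $x$.
> 3. Clip $x$ to $[-1,1]$. Negate it if it has more entries $+1$ than $-1$.
> 4. Multiply each row $u$ by $(1+x(u))^{1/p}$ and delete the zero rows.

*Proof of Theorem 2.2.* Consider one pass through the loop. At least a tenth of the split rows are deleted, so at most $0.945m$ remain. Clipping changes each coordinate by at most $\sqrt\gamma\le\sqrt\tau$. By Lemma 5.4, the relative error in $\|\mathbf Ax\|_p^p$ is $O(\sqrt\tau)$.

To sample $\mathcal D_u$, stop Generate after $L=\lceil2\log_2(1/\gamma)\rceil$ calls and output $0$ if it has not finished. Every call aborts with probability at least $1/2$, so this changes the distribution by at most $\gamma^2$.

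A cluster built within $L$ calls has $H_C\le2^{O(L)}$. By (1), each seal adds measure at most $H_C^2$ to the supports. Thus all the vectors $a_C,b_C,f_C$ that occur have at most $2^{O(L)}/\tau$ nonzero entries. These are the only vectors that need to be multiplied by $P$, so one sample takes $m\gamma^{-O(1)}$ time.

The whole pass takes $m^\omega\gamma^{-O(1)}=m^{\omega+O(\theta)}(m/d)^{O(1)}$ time. Rescaling $\theta$ finishes the proof. ∎

*Proof of Theorem 2.1.* The row counts decrease geometrically. So the errors $O(\sqrt{d/m})$ sum to at most $\epsilon/4$ when the constant in the stopping rule is large enough. The failure probabilities also sum geometrically.

After the first step, $m/d\le O(\epsilon^{-2}\log^{O(1)}n)$. The loop therefore takes $d^{\omega+\theta}\epsilon^{-O(1)}\log^{O(1)}n$ time. We may assume $\theta\le1$ and $n\le\mathrm{nnz}(\mathbf A)$. The inequality $ab\le a^{1+\theta}+b^{1+1/\theta}$ absorbs the powers of $\log n$ into $O(\mathrm{nnz}(\mathbf A))$, after rescaling $\theta$ once more. ∎

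## References

- [AKW14] A. Andoni, R. Krauthgamer, D. Woodruff. The sketching complexity of graph cuts. Preprint, 2014.
- [BL06] Y. Bilu, N. Linial. Lifts, discrepancy and nearly optimal spectral gap. *Combinatorica*, 2006.
- [BLV22] N. Bansal, A. Laddha, S. Vempala. A unified approach to discrepancy minimization. *RANDOM*, 2022.
- [BSS12] J. Batson, D. Spielman, N. Srivastava. Twice-Ramanujan sparsifiers. *SIAM J. Comput.*, 2012.
- [CP15] M. Cohen, R. Peng. $\ell_p$ row sampling by Lewis weights. *STOC*, 2015. arXiv:1412.0588.
- [DK26a] F. Dai, E. Kosov. Empirical approximation of $L_p$ norms for $p\in(0,2)$. arXiv:2611.05930.
- [DK26b] F. Dai, E. Kosov. Weighted empirical approximation of $L_p$ norms for $p\in(1,2)$. arXiv:2612.02223.
- [DK26c] F. Dai, E. Kosov. Linear-size simultaneous equal-weight sampling discretization in $L_p$ for $0<p\le2$. arXiv:2612.13781.
- [ERRS26] F. Eisenbrand, T. Rothvoss, M. Russo, R. Skorupinski. Optimal zonotope containment via adaptive Gaussian sampling. arXiv:2605.04183.
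- [FK99] A. Frieze, R. Kannan. Quick approximation to matrices and applications. *Combinatorica*, 1999.
- [Kar93] D. Karger. Global min-cuts in RNC, and other ramifications of a simple min-cut algorithm. *SODA*, 1993.
- [LM15] S. Lovett, R. Meka. Constructive discrepancy minimization by walking on the edges. *SIAM J. Comput.*, 2015.
- [LMP13] M. Li, G. Miller, R. Peng. Iterative row sampling. *FOCS*, 2013. arXiv:1211.2713.
- [LS15] Y. T. Lee, H. Sun. Constructing linear-sized spectral sparsification in almost-linear time. *FOCS*, 2015.
- [LT91] M. Ledoux, M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.
- [Pis12] G. Pisier. Grothendieck's theorem, past and present. *Bull. Amer. Math. Soc.*, 2012.
- [RR20] V. Reis, T. Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. *SODA*, 2020.
- [RR26] V. Reis, T. Rothvoss. Linear-size $\ell_1$ sparsifiers. arXiv:2606.28147.
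- [WY23] D. Woodruff, T. Yasuda. Online Lewis weight sampling. *SODA*, 2023. arXiv:2207.08268.

## A Deferred Proofs from Section 4

Both merging lemmas follow one plan. While many members have noticeable weight, we merge them. If a large interaction remains, we cluster a tiny random *seed*, and this gives many members noticeable weight again. When no large interaction remains, we recurse on a set of at most $N/4$ exceptional members.

Throughout this appendix,
$$\rho=K^{-200},\qquad\eta=\rho^{12}.$$
The *degree* of a member $C$ is $\sum_{D\ne C}W(C,D)$. A family is *busy* if at least $N/K^{50}$ members have degree at least $\eta$.

### A.1 Merging Steps and Seeds

**Lemma A.1.** *A busy family with at most $2N$ members and size at most $\rho^{-2}N$ has a coarsening with $b\ge N/(4K^{50})$ fewer members, at additional cost $O(b\log K)$.*

*Proof.* Use Lemma 4.3(3) with $\kappa=\eta/(8K^{50})$ and $M=\rho^{-3}$, and leave the singleton groups untouched. Their degrees sum to at most $4\kappa N$, so at most $N/(2K^{50})$ of them have degree at least $\eta$. The other groups therefore contain between $N/(2K^{50})$ and $2b$ members. The size terms in the cost total at most $\rho N\le b$. ∎

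**Lemma A.2.** *Suppose an $(N,K)$-bounded family is not busy, and let $\lambda$ be a probability vector on it. Then it splits as $X\cup Y$, where $\#X\le N/4$ and each $j\in Y$ has degree below $\eta$, size at most $16K$, and $\lambda_j\le16/N$.*

*Proof.* The three conditions exclude at most $N/K^{50}$, $N/16$ and $N/16$ members. ∎

The next lemma says that an interaction captured within a random seed is also felt outside it.

**Lemma A.3.** *Let $G$ be an $I\times J$ matrix. Let $\mu\in[0,1]^I$ and $\nu\in[0,1]^J$ each have sum at most $N'$, and assume $\sum_{i,j}\mu_i\nu_jG_{ij}^2\le\rho^5N'$.*

*Let $R\subseteq I$ contain each $i$ independently with probability $\rho\mu_i$, and let $R'\subseteq J$ contain each $j$ independently with probability $\rho\nu_j$. Assume that $R$ and $R'$ are independent, or that $\mu\equiv1$. Choose disjoint sets $R_D\subseteq R$ and disjoint sets $R'_D\subseteq R'$, depending arbitrarily on $R$ and $R'$. Put*
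$$\mathcal E=\sum_D\sum_{i\in R_D,\,j\in R'_D}G_{ij},\qquad J^*=\Big\{j:\sum_D\Big(\sum_{i\in R_D}G_{ij}\Big)^2\ge\rho^3\Big\},$$
$$\Gamma=\max_{\sigma,\sigma'}\sum_{i\in I,\,j\in J^*}\mu_i\nu_j\sigma_iG_{ij}\sigma'_j .$$
*Then $\mathbb E|\mathcal E|\le\rho^2\,\mathbb E\Gamma+5\rho^{5/2}N'$.*

*Proof.* Take independent uniform signs $\varepsilon_D$ and let $F_j=\sum_D\varepsilon_D\sum_{i\in R_D}G_{ij}$. Then $|\mathcal E|\le\mathbb E_\varepsilon\sum_{j\in R'}|F_j|$.

Apply Fact 3.2 to $R'$. Use the cube $[-1,1]^R$ in the independent case, and the cube $[-1,1]^I$ when $\mu\equiv1$. In both cases,
$$\sum_{j\in R'}|F_j|\le\rho\sum_j\nu_j|F_j|+\Delta_1,\qquad\mathbb E\Delta_1\le2\sum_i\mu_i\Big(\rho\sum_j\nu_jG_{ij}^2\Big)^{1/2}\le2\rho^3N'.$$
For $j\notin J^*$ we have $\mathbb E_\varepsilon|F_j|\le\rho^{3/2}$. For the remaining indices put $\sigma'_j=\mathrm{sign}F_j$. Then
$$\sum_{j\in J^*}\nu_j|F_j|\le\sum_{i\in R}\Big|\sum_{j\in J^*}\nu_jG_{ij}\sigma'_j\Big|\le\rho\Gamma+\Delta_2 .$$
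Here $\mathbb E\Delta_2\le2\rho^3N'$, by Fact 3.2 applied to $R$ and the cube $[-1,1]^J$. Adding the bounds proves the lemma. ∎

### A.2 Proof of Lemma 4.4

Coarsening multiplies the defect by at most $6$. To see this, split a set of new members at random into two parts, and let $I_1,I_2$ be the corresponding sets of old members. The new value of $e$ on that set is $2\,\mathbb E[e(I_1\cup I_2)-e(I_1)-e(I_2)]$.

We prove the cost bound $C^*N\log K$ by induction on $\lfloor\log_2N\rfloor$, for all $K$ at once. The case $N<2$ is trivial.

While the family is busy, apply Lemma A.1. When it is not busy, let $G$ denote the current matrix with its diagonal set to zero, so that $\|G\|_\square\le2KN$. Take $\lambda$ from Fact 3.3 and $X,Y$ from Lemma A.2. By Lemma 4.2, $\sum_{j\in Y}\sum_iG_{ij}^2\le\eta N$. Define
$$q(I)=\sum_{i\in I,\ j\in I\cap Y}G_{ij}=\tfrac12\big(e(I)+e(I\cap Y)-e(I\cap X)\big).$$

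**Case 1: $|q(I)|\le N/(6K)$ for all $I$.** Apply the induction hypothesis to $X$ with parameters $(N/4,4K)$, and stop. We have
$$e(I)=e(I\cap X)+2q(I)-q(I\cap Y),$$
and merging within $X$ does not change $q$. So the defect is at most $N/(16K)+N/(2K)\le N/K$.

**Case 2: $|q(I)|>N/(6K)$ for some $I$.** Sample $R\subseteq I$ at rate $\rho$, so that $\mathbb Eq(R)=\rho^2q(I)$.

If $\#R\le\sqrt\rho N$, apply the induction hypothesis with parameters $(\sqrt\rho N,\rho^{-2})$ three times: to $R\cap X$, to $R\cap Y$, and to the union of the two results. This partitions $R$ into sets $R_D$. Each application has defect at most $\rho^{5/2}N$, so
$$\Big|q(R)-\sum_Dq(R_D)\Big|\le\tfrac12(1+6+6)\rho^{5/2}N.$$
If $\#R>\sqrt\rho N$, use the one-part partition, which satisfies the same inequality. This happens with probability at most $\sqrt\rho$.

Apply Lemma A.3 with unit weights, $J=I\cap Y$, $R'=R\cap Y$ and $R'_D=R_D\cap Y$. It gives $\mathbb E\Gamma\ge N/(7K)$. Fact 3.3 gives $\Gamma\le32K\sqrt{N\,\#J^*}$, so $\mathbb E\,\#J^*\ge N/K^5$. Some outcome therefore has
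$$\#R\le\sqrt\rho N,\qquad\#(J^*\setminus R)\ge N/K^{50}.$$
Merge the sets $R_D$ of that outcome. By Lemma 4.2, every member of $J^*\setminus R$ now has degree at least $\rho^3$. The family is busy again, and we continue.

**Cost.** Lemma A.1 is used at most $4K^{50}$ times, at total cost at most $C_0N\log K$ for an absolute constant $C_0$. The seeds cost at most
$$4K^{50}\cdot3C^*\sqrt\rho N\log\rho^{-2}\le\tfrac14C^*N\log K.$$
The final call on $X$ costs at most $\frac12C^*N\log K$. So $C^*=4C_0$ suffices. ∎

### A.3 Proof of Lemma 4.5

We use the same induction, and again apply Lemma A.1 while the family is busy. Suppose it is not busy.

Boundedness gives $\|w_I\|^2\le KN$ for every subfamily $I$. Hence $\|w_\sigma\|\le2\sqrt{KN}$ and $\|G_1\|_\square\le4KN$. Take $\lambda$ for $G_1$ from Fact 3.3, and take $X,Y$ from Lemma A.2. If $Y$ is empty, we recurse on $X$ at once.

Partition the rows into sets $T_j$, $j\in Y$, such that on $T_j$ the value $|w_j|$ is the largest among the members of $Y$. Put
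$$w^*=\sum_{j\in Y}w_j1_{T_j},\qquad\tilde w_j=w_j(1-1_{T_j}),\qquad V=\sum_{j\in Y}\tilde w_j^2 .$$
Then $w=w_X+w^*+\tilde w_Y$. Since $V^2\le\sum_{i\ne j\in Y}w_i^2w_j^2$, the degree bound gives $\|V\|^2\le\eta N$. Fact 3.3 and the size bound on $Y$ give
$$\|\tilde w_\sigma\|\le20\sqrt{K\,\#J}\qquad\text{for }\sigma\text{ supported on }J\subseteq Y. \tag{10}$$

Define
$$\Omega=\{\max(|w|,|w_X|,|w^*|)>1\},\qquad Z=\{u\in\Omega:\min(|w_X|,|w^*|)\ge K^{-2}\}.$$
Then $|\Omega|\le3KN$. For every $\varphi$ as in the lemma we have $|\varphi(y)|\le y^2$, and so
$$\Big|\varphi(w)-\varphi(w_X)-\sum_{j\in Y}\varphi(w_j)\Big|\le1_\Omega\big(|\tilde w_Y|+2\min(|w_X|,|w^*|)\big)+V. \tag{11}$$

**Stopping.** Suppose that $\|1_\Omega\tilde w_Y\|^2\le N/K^2$ and $|Z|\le N/K^{16}$. By (1), $|w^*|\le(16K)^6\le K^7$. The right side of (11) then has norm $O(\sqrt N/K)\le\frac34\sqrt{N/K}$. Apply the induction hypothesis to $X$ with parameters $(N/4,4K)$. This adds an error of norm at most $\frac14\sqrt{N/K}$, and we are done.

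**Drawing a seed.** Otherwise we are in one of two cases. In each we define a subfamily $I_0$, functions $y_i$ for $i\in I_0$, and a function $r$.

- *Case (i):* $\|1_\Omega\tilde w_Y\|^2>N/K^2$. Take $I_0=Y$, $y_i=\tilde w_i$ and $r=1_\Omega\tilde w_Y$.
- *Case (ii):* $|Z|>N/K^{16}$. Take $I_0=X$, $y_i=w_i$ and $r=1_Z\,\mathrm{sign}(w_X)$.

In both cases,
$$\|r\|_1,\ \|r\|^2\le4KN,\qquad\sum_i\langle y_i,r\rangle\ge N/K^{18},\qquad\int|r|\sum_iy_i^2\le\rho^5N. \tag{12}$$
The last integral is at most $\|r\|\|V\|$ in case (i). In case (ii) it is at most $K^4\sum_{i\in X,j\in Y}\int w_i^2w_j^2\le K^4\eta N$.

Sample $R_0\subseteq I_0$ at rate $\rho$. Independently, draw probes by $\mathrm{Sample}(r,\rho)$. In case (i), discard the probes that lie in $\bigcup_{j\in R_0}T_j$. At every remaining probe, $y_i=w_i$ for all $i\in R_0$. The *seed* consists of $R_0$ and the remaining probes. If $b$ is the sum of these probes, then
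$$\mathbb E\langle w_{R_0},b\rangle\ge\rho^2(1-\rho)N/K^{18}.$$

Call the seed *affordable* if all of the following hold:

- its number of members and the cost of its probes are each at most $\sqrt\rho N$;
- $\max_\sigma\|Pb_\sigma\|^2\le N/\rho$;
- $\|G_2\|_\square\le N/\rho$ on the seed.

The first two quantities have expectation $O(\rho KN\log K)$. By (4), $\mathbb E\max_\sigma\|Pb_\sigma\|\le\sqrt N$. Also $\|G_2\|_\square\le2\max_\sigma\sum_{\text{probes }v}|y_\sigma(v)|$, which has expectation at most $N$ by Fact 3.2, (12) and the bound $\|y_\sigma\|\le20\sqrt{KN}$. By Markov's inequality, the seed is affordable except with probability $K^{-97}$.

If the seed is affordable, every coarsening of the family together with the probes has size at most $\rho^{-3/2}N$. In that event, apply Lemma 4.4 to the seed with $G_2$ and parameters $(\sqrt\rho N,\rho^{-2})$, obtaining clusters $D$. Otherwise regard the seed as a single $D$. In either event,
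$$\sum_D\langle w_D,b_D\rangle\ge\langle w_{R_0},b\rangle-\rho^{5/2}N.$$

Apply Lemma A.3 with $N'=4KN$ to the matrix with entries $y_i(v)\,\mathrm{sign}\,r(v)$. One index set is $I_0$, with unit weights. The other consists of the pairs $(v,l)$ with $\nu_{vl}>0$, with weights $\nu_{vl}$. Let $J$ be the first of these sets in case (i) and the second in case (ii). We get $\mathbb E\Gamma\ge N/K^{19}$.

Let $\nu^*\le4KN$ be the total weight of $J^*$. Then $\Gamma\le K^2\sqrt{N\nu^*}$, by (10) in case (i) and by $\|w_\sigma\|\le2\sqrt{KN}$ in case (ii). Thus $\mathbb E\nu^*\ge N/K^{42}$. So with probability at least $K^{-45}\ge\rho$, the seed is affordable and $\nu^*\ge N/K^{43}$. We condition on this event, as Section 4.2 permits, and replace $R_0$ by the clusters $D$.

**The family is now busy.** In case (i), omit from $J^*$ the members of $R_0$ and those $j$ for which $T_j$ contains a remaining probe. At most $\sqrt\rho N$ members are omitted. Each other $j\in J^*$ has $\sum_DG_2(j,D)^2\ge\rho^3$, and hence degree at least $\eta$ by Lemma 4.2.

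In case (ii), $J^*$ is a subset of $Z$ of measure $\nu^*$, on which $\sum_Dw_D^2\ge\rho^3$. Each $j\in Y$ has $|Z\cap T_j|\le K^4\|w_j\|^2\le16K^5$. So at least $N/K^{50}$ members of $Y$ have $|J^*\cap T_j|\ge K^{-44}$. Each of these has degree at least
$$\sum_D\int w_j^2w_D^2\ge K^{-48}\rho^3\ge\eta.$$

**Cost.** Apply Lemma A.1, which removes $b'\ge N/(4K^{50})$ members. Then delete the clusters that consist only of probes, and spend the other probes. The result is a coarsening of the original family with spent leaves added, so it is again $(N,K)$-bounded. It has at least $b'-\sqrt\rho N\ge b'/2$ fewer members than before the seed was drawn.

Creating, decoupling and spending the probes costs $O(\sqrt\rho N\log K)$. For the spending, note that at most $\sqrt\rho N$ clusters are involved, and use $\log y\le\log\rho^{-3}+\rho^3y$. The whole step therefore costs $O(b'\log K)$.

Before the recursive call, the total cost is thus $O(N\log K)$, and at most $8K^{50}$ samples are drawn. So the hypothesis on the number of samples holds with $4K$ in place of $K$. Over all levels of recursion the cost is $\sum_{i\ge0}O(4^{-i}N\log(4^iK))=O(N\log K)$. ∎

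## B Deferred Proofs from Section 5

*Proof of Lemma 5.5.* Let $q$ be a large even constant, $\Lambda=4q+1$, $T=2\gamma^{-2}$ and $x_0=0$. Define
$$Z_i(v)=\exp\big(x_i\cdot v-(4q+i\gamma^2/2)|v|_2^2\big),$$
$$\Phi_{u,i}=\mathbb E_{v\sim\mathcal D_u}Z_i(v),\qquad\nabla_{u,i}=\mathbb E_{v\sim\mathcal D_u}[Z_i(v)\,v].$$
At each step $i<T$, do the following.

1. For each $u$, form empirical estimates $\hat\Phi_{u,i}$ and $\hat\nabla_{u,i}$ from $\gamma^{-4}$ fresh samples.
2. Mark $u$ permanently if $\hat\Phi_{u,i}\ge20$.
3. Let $\Pi_i$ project onto the vectors that vanish wherever $|x_i(u)|\ge1$ and are orthogonal to $\hat\nabla_{u,i}$ for every marked $u$.
4. Set $x_{i+1}=x_i+\Delta_i$, where $\Delta_i\sim N(0,\gamma^2\Pi_i)$.

Each projection takes $O(m^\omega)$ time.

*Moments.* Write $\|\cdot\|_{(q)}$ for the $L_q$ norm over the randomness of the algorithm. Each $Z_i(v)$ is a supermartingale, and $\|Z_i(v)\|_{(q)}\le e^{-3q|v|_2^2}$. By the Minkowski and Marcinkiewicz–Zygmund inequalities, both estimates have error $O(\gamma^2)$ in this norm, including the bias of the sampler.

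Put $R_{u,i}=\Phi_{u,i+1}-\Phi_{u,i}-\nabla_{u,i}\cdot\Delta_i$. Its conditional mean is nonpositive. The inequality $|e^{a-b}-1-a|\le(a^2+b)e^{|a|}$, valid for $b\ge0$, gives $\|R_{u,i}\|_{(q)}=O(\gamma^2)$. Each of the following therefore has $L_q$ norm $O(\gamma)$, the last by the Burkholder and Doob inequalities:
$$|\hat\Phi_{u,i}-\Phi_{u,i}|,\qquad|\Phi_{u,i+1}-\Phi_{u,i}|,\qquad|\Delta_i(u)|,$$
$$\sum_i\big|(\nabla_{u,i}-\hat\nabla_{u,i})\cdot\Delta_i\big|,\qquad\max_{i_0}\Big(\sum_{i\ge i_0}R_{u,i}\Big)_+ .$$
All of them are at most $\sqrt\gamma$, except with probability $O(mT\gamma^{q/2})\le m^{-c-1}$.

In that event $\|x_T\|_\infty\le1+\sqrt\gamma$. Up to and including the step at which $u$ is marked, $\Phi_{u,i}\le20+2\sqrt\gamma$. From that step on, $\hat\nabla_{u,i}\cdot\Delta_i=0$. Hence $\Phi_{u,T}\le20+4\sqrt\gamma\le25$, which is (8).

*Progress.* Since $\Phi_{u,i}$ is a nonnegative supermartingale with $\Phi_{u,0}\le1$, each $u$ is marked with probability at most $1/19+m^{-c-1}\le0.1$. Also $\mathbb E\,x_T(u)^2\le\mathbb E(1+\max_i|\Delta_i(u)|)^2\le1.2$.

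Let $F$ be the number of coordinates with $|x_T(u)|\ge1$. Then
$$1.2m\ge\mathbb E|x_T|_2^2=\gamma^2\sum_i\mathbb E\,\mathrm{rank}\,\Pi_i\ge2(0.9m-\mathbb EF).$$
So $\mathbb EF\ge0.3m$, and $F\ge m/5$ with probability at least $1/8$. Repeat the walk $O(\log m)$ times and return an outcome with $F\ge m/5$. A union bound over the repetitions gives the stated probability. ∎

*Proof of Lemma 5.6.* We use the iteration of [CP15] with a floor $\tau_0=40d/m$. For weights $\mu\ge\tau_0$, with $D=\mathrm{diag}(\mu)$, define
$$\mathcal T(\mu)_i=\max\Big(\tau_0,\ \big(\mathbf A_i(\mathbf A^TD^{1-2/p}\mathbf A)^{+}\mathbf A_i^T\big)^{p/2}\Big).$$
This map contracts the distance $\|\log\mu-\log\mu'\|_\infty$ by a factor $1-p/2\le1/2$. Start from $\mu=\mathbf 1$, for which $\mathcal T(\mu)\in[\tau_0,1]^m$. After $O(\log\log m)$ iterations, $\mu$ and $\mathcal T(\mu)$ agree within a factor of $2$.

Let $L_i$ be the leverage scores of $D^{1/2-1/p}\mathbf A$. Then $L_i\le4\mu_i$ for all $i$, and $L_i\ge\mu_i/4$ whenever $\mu_i>2\tau_0$.

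Replace row $i$ by $k_i=\lceil\mu_i/(2\tau_0)\rceil$ copies of $k_i^{-1/p}\mathbf A_i$. This preserves $\|\mathbf Ax\|_p$. Since $\sum_iL_i\le d$, it adds at most $2d/\tau_0=m/20$ rows.

The new Gram matrix is $\sum_ik_i^{1-2/p}\mathbf A_i^T\mathbf A_i$, and $k_i/\mu_i\in[1/(2\tau_0),1/\tau_0]$. So the copies of row $i$ have total leverage at most $2L_i$. Each copy has leverage at most $8\mu_i/k_i\le16\tau_0=\tau$. ∎
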